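\documentclass[12pt]{amsart}
\usepackage{fullpage,amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\III}{\mathrm{III}}
\newcommand{\ps}[1]{[\![#1]\!]}

\begin{document}

\title{Galois Orbits of Newforms of Level 8}
\author{Claude}
\date{Autonomous unpublished manuscript}

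\begin{abstract}
We prove a power saving towards the generalized Maeda conjecture in level $8$, valid in all weights. We first develop a recursion for $2$-adic Hankel determinants, and then use it to partition the newforms of weight $k$ by means of the binary digits of $k$. We deduce that these newforms make up $O(k^{11/12})$ Galois orbits, that almost all of them have coefficient field of degree at least $k^{1/9-\varepsilon}$, and that only $O(k^{1/2})$ have degree below any fixed bound.
\end{abstract}

\maketitle

\section{Introduction}

Let $k\geq 4$ be even and let $S_k^{\mathrm{new}}(N)$ be the new subspace of the cusp forms of weight $k$ on $\Gamma_0(N)$. The Hecke eigenvalues of a newform $f\in S_k^{\mathrm{new}}(N)$ generate a number field
$$K_f=\Q(a_p(f):p\nmid N),$$
whose degree is the size of the Galois orbit of $f$.

Much is known about the $p$-adic behavior of these eigenvalues as the weight varies. In level one, Hatada \cite{hatada} found congruences modulo powers of $2$, Buzzard and Calegari \cite{bc} predicted the whole $2$-adic Newton polygon of $T_2$, and Chiriac and Jorza \cite{cj} verified an initial part of this prediction in large weight. The ghost conjecture \cite{bp} extends it to other primes and levels, and is proved under genericity hypotheses in \cite{ltxz}. As \cite{cj} points out, the same Hecke polynomials are the subject of Maeda's conjecture \cite{hm}, according to which the eigenforms of level one and given weight are all Galois conjugate. Tsaknias \cite{tsaknias} proposed an extension to all levels, whose weakest form is:

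\begin{conjecture}[Maeda-Tsaknias]\label{c:mt}
For fixed $N$, the number of Galois orbits of newforms in $S_k^{\mathrm{new}}(N)$ is bounded independently of $k$.
\end{conjecture}

Lower bounds for the number of orbits are given in \cite{dpt}, and Roberts \cite{roberts} conjectures that no non-CM newform of large weight has $K_f=\Q$. If the weight is fixed and the level grows, a Hecke eigenvalue of bounded degree has finitely many possible values, and equidistribution forces large coefficient fields \cite{serre,bpr}. This argument fails when the weight grows. The slopes predicted in level one do not help either, being integers. We know of no level for which the trivial bound $O(k)$ in Conjecture \ref{c:mt} had been improved to $o(k)$, or for which the rational newforms had been shown to have density zero.

Our main result does both for $N=8$, where there are $\lfloor k/4\rfloor$ newforms of weight $k$.

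\begin{theorem}\label{MainTh}
For all even $k\geq 4$, the newforms in $S_k^{\mathrm{new}}(8)$ have the following properties.
\begin{enumerate}
\item They make up $O(k^{11/12})$ Galois orbits.
\item For every $\varepsilon>0$ there is $\delta>0$ such that all but $O_\varepsilon(k^{1-\delta})$ of them satisfy $[K_f:\Q]\geq k^{1/9-\varepsilon}$.
\item For every $E$, at most $O_E(k^{1/2})$ of them satisfy $[K_f:\Q]\leq E$.
\item At least one of them satisfies $[K_f:\Q]\gg k^{1/3}$.
\end{enumerate}
\end{theorem}

The large degrees come from wild ramification at $2$. Level $8$ is the first at which the local component is one of Weil's exceptional supercuspidal representations \cite{weil,dpt}. We realize $T_5$ on spherical harmonics, as in \cite{lps}, and show that each eigenvector solves a second order $2$-adic differential equation. This forces a Hankel determinant of size $\lfloor k/4\rfloor$ to vanish. We then halve the size repeatedly, one binary digit at a time, and so attach to each newform an \emph{itinerary}. Theorem \ref{t:partition} counts exactly the newforms with a given itinerary, and Theorem \ref{t:ram} bounds their ramification from below.

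Several of the ingredients have antecedents. Over $\C$, the link between polynomial solutions and vanishing Hankel determinants is used for the quartic oscillator by Bertola, Chavez-Heredia and Grava \cite{bcg}. The halving step combines Frobenius descent \cite{cd} with the renormalization of orthogonal polynomials under a quadratic map \cite{bbm}. The idea of iterating it was suggested by Higgs-de Rham flows \cite{lsz} and by the digit recursions of Hilbert-Kunz theory \cite{hanmonsky}.

Theorem \ref{MainTh} falls short of Conjecture \ref{c:mt}, and says nothing about level one. Its first exponent is, however, close to the best that ramification at $2$ can give. Indeed, the proof yields the following, which becomes false if $11/12$ is replaced by $0.91$ (Remark \ref{r:sharp}).

\begin{corollary}\label{cor}
The characteristic polynomial of $T_5$ on $S_k^{\mathrm{new}}(8)$ is squarefree, and has $O(k^{11/12})$ irreducible factors over the maximal unramified extension of $\Q_2$.
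\end{corollary}

The paper has four further sections. In \S\ref{s:hankel} we develop the recursion for Hankel determinants, and in \S\ref{s:hecke} we apply it to $T_5$. In \S\ref{s:ram} we study ramification along an itinerary, and in \S\ref{s:maeda} we prove Theorem \ref{MainTh}. The Appendix lists the resulting partitions of the newforms in small weights.

\section{Hankel determinants of 2-adic series}\label{s:hankel}

Let $\cO$ be the ring of integers of $\C_2$, and fix $\varpi\in\cO$ with $\varpi^3=2$. Let $\cE=\cE(x)$ be the ring of series $F=\sum_{i\in\Z}c_ix^i$ over $\C_2$ with $\|F\|=\sup|c_i|<\infty$ and $c_i\to0$ as $i\to-\infty$. We write $F=[F]_++[F]_-$ and $\cE=\cE_+\oplus\cE_-$ for the splitting into exponents $\geq0$ and $<0$. A congruence $F\equiv G\pmod c$ means $\|F-G\|\leq|c|$. For a formal series $F=\sum_{i\geq1}F_ix^{-i}$ we put
$$\tau_N(F)=\det(F_{i+j+1})_{0\leq i,j<N}.$$
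The kernel of this matrix consists of the polynomials $P$ with $\deg P<N$ and $\deg[PF]_-<-N$, where the degree is the largest exponent that occurs.

\begin{definition}
A \emph{frame of index $N$} for $F$ is a matrix $\left(\begin{smallmatrix}P&R\\ \tilde P&\tilde R\end{smallmatrix}\right)$ such that $P$, $\tilde P$, $R-PF$, $\tilde R-\tilde PF$ are polynomials, and
$$\deg P=N>\deg\tilde P,\qquad \deg\tilde R=-N>\deg R.$$
Its \emph{ratios} are $m^+=R/\tilde R$ and $m^-=\tilde P/P$, expanded as $\sum_{i\geq1}m_i^\pm x^{-i}$. The frame is \emph{integral} if $x^{-N}P$ and $x^N\tilde R$ are scalar multiples of elements of $1+x^{-1}\cO\ps{x^{-1}}$, and the ratios have bounded coefficients with $\|m^+\|\|m^-\|\leq1$.
\end{definition}

The determinant of a frame is a nonzero constant. If $A$ is in the kernel of the Hankel matrix of size $N$, the determinant of $(A,[AF]_-)$ with either row is a polynomial of negative degree, so $A=0$. Thus the existence of a frame implies $\tau_N(F)\neq0$. Consequently the rows are unique up to scalars and depend rationally on the $F_i$. Moreover $\tau_{N+1}(F)=0$ if and only if $m_1^+=0$, and then $P$ spans the kernel.

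\begin{lemma}\label{l:unit}
Let $F\in\cE_-$ have an integral frame of index $N$ with $m^\pm\in\cE_-$ and $\eta=\|m^+\|\|m^-\|<1$, and let $\theta\in1+x\cO\ps x$. Then $[\theta F]_-$ has an integral frame of index $N$ whose ratios are within $\eta\|m^\pm\|$ of $[\theta^{\pm1}m^\pm]_-$, and whose first entry is within $\eta\|P\|$ of $P$.
\end{lemma}

\begin{proof}
By the contraction principle there are $\alpha,\beta,\tilde\alpha,\tilde\beta\in\cE_+$ with
\begin{align*}
\alpha&=1-[\beta m^-]_+,&\theta\beta&=-[\theta\alpha m^+]_+,\\
\tilde\alpha&=-[\tilde\beta m^-]_+,&\theta\tilde\beta&=1-[\theta\tilde\alpha m^+]_+.
\end{align*}
They satisfy $\|\alpha-1\|,\|\tilde\beta-\theta^{-1}\|\leq\eta$, $\|\beta\|\leq\|m^+\|$ and $\|\tilde\alpha\|\leq\|m^-\|$. We have
$$\begin{pmatrix}\alpha&\beta\\ \tilde\alpha&\tilde\beta\end{pmatrix}
\begin{pmatrix}P&\theta R\\ \tilde P&\theta\tilde R\end{pmatrix}
=\begin{pmatrix}P(1+[\beta m^-]_-)&\tilde R[\theta\alpha m^+]_-\\
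P[\tilde\beta m^-]_-&\tilde R(1+[\theta\tilde\alpha m^+]_-)\end{pmatrix}.$$
The left side shows that the first column lies in $\cE_+$, and that the second is $[\theta F]_-$ times the first modulo $\cE_+$. The right side gives the required degrees and estimates.
\end{proof}

We now specify the series of interest. For $a=\sum a_is^i\in\cO\ps s$ with $a_0\equiv a_1\equiv0\pmod2$ and $a_2$ a unit, let
$$\Sigma(a)=\{F\in\cE_-(s):[2F'-aF]_-=0\}.$$
The map $F\mapsto([2F'-aF]_-,F_1,F_2)$ from $\cE_-$ to $\cE_-\oplus\C_2^2$ is bijective on unit balls modulo $2$, and is therefore bijective. Hence $(F_1,F_2)$ identifies $\Sigma(a)$ with $\C_2^2$. The same argument works with coefficients in a finite extension of $\Q_2$ or in a Tate algebra. We call $a$ \emph{stable} if
$$a_0\equiv a_3\equiv0\pmod{\varpi^4},\qquad a_1\equiv0\pmod{\varpi^5},\qquad a_2\equiv1\pmod\varpi.$$
We write $\hat F(x)=F(\varpi x)$ and $w(x)=\varpi^{-2}a(\varpi x)$, so that the equation becomes $[\hat F'-w\hat F]_-=0$. For stable $a$ we have $w\equiv x^2\pmod\varpi$.

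\begin{lemma}\label{l:descent}
If $a$ is stable, there are a stable $\omega$ and a series $\theta\in1+x\cO\ps x$ such that
$$\hat F=[\theta(x)G(x^2)]_-$$
defines a bijection $G\mapsto F$ from $\Sigma(\omega)$ to $\Sigma(a)$. Each of $\theta^{\pm1}$ is congruent modulo $(\varpi^2,x^6)$ to $1+cx^3$ for some $c\equiv1\pmod\varpi$. The coefficients of $\omega$ and $\theta$ are universal polynomials over $\Z_2$ in those of $w$.
\end{lemma}

\begin{proof}
Split $w=w_{\rm ev}+w_{\rm odd}$ into even and odd parts, and let $I=\int_0^xw_{\rm ev}\in\cO\ps x$. The odd series $\tanh$ has coefficients in $\Z_2$, because $\tanh'=1-\tanh^2$. Define
$$\theta=1+\tanh I,\qquad x\,\omega(x^2)=w_{\rm odd}+w_{\rm ev}\tanh I.$$
We have $w_i=\varpi^{i-2}a_i$, so $I\equiv w_2x^3/3\pmod{\varpi^2}$, which gives the claim on $\theta^{\pm1}$. Next,
\begin{align*}
\omega_0&=w_1+w_0^2,&\omega_2&\equiv w_5+\tfrac13w_2^2\pmod{w_0},\\
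\omega_1&=w_3+\tfrac43w_0w_2-\tfrac13w_0^4,&\omega_3&\equiv w_7+\tfrac87w_0w_6+\tfrac8{15}w_2w_4\pmod{w_0^2},
\end{align*}
so $\omega$ is stable. Since $\theta'/\theta+x\omega(x^2)=w$, the map sends $\Sigma(\omega)$ to $\Sigma(a)$. It is injective because the even part of $\hat F$ is $G(x^2)$, and both spaces have dimension two.
\end{proof}

\begin{definition}
A nonzero series $m=\sum_{i\geq1}m_ix^{-i}$ with $\|m\|=\max(|m_1|,|m_2|)$ has
\begin{itemize}
\item \emph{type} $\I$ if $|m_2|\leq|m_1|$, and then its \emph{coordinate} is $z=m_2/m_1\in\cO$;
\item \emph{type} $\II$ if $|m_1|,|m_3|\leq|\varpi m_2|$, and then its coordinate is $z=m_1/(\varpi m_2)\in\cO$;
\item \emph{type} $\III$ if $|\varpi m_2|<|m_1|<|m_2|$.
\end{itemize}
\end{definition}

Fix $n\geq0$, with binary digits $d_1\dots d_J$ read from the left ($J=0$ if $n=0$). Let $n_j$ be the number with digits $d_1\dots d_j$, so $n_0=0$. Given a stable $a$ and a nonzero $F\in\Sigma(a)$, put $F^{(J)}=F$, and let $F^{(j-1)}$ be the preimage of $F^{(j)}$ in Lemma \ref{l:descent}.

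\begin{proposition}\label{p:rules}
There are signs $\epsilon_0=+,\epsilon_1,\dots,\epsilon_J$ such that $\hat F^{(j)}$ has an integral frame, of index $n_j$ if $\epsilon_j=+$ and $n_j+1$ if $\epsilon_j=-$, whose ratio $m^{\epsilon_j}$ has one of the three types. Let $z_j$ be its coordinate, and call step $j$ \emph{active} if $(\epsilon_{j-1},d_j)$ is $(+,1)$ or $(-,0)$. The passage from $j-1$ to $j$ obeys the following rules.
\begin{enumerate}
\item[(a)] Type $\I$ leads to type $\II$ with $z_j\equiv z_{j-1}\pmod\varpi$. The sign changes if and only if the step is active.
\item[(b)] In an inactive step, type $\II$ leads to type $\I$ with $z_j\equiv z_{j-1}\pmod\varpi$.
\item[(c)] In an active step, type $\II$ with $|z_{j-1}|=1$ leads to type $\I$ with $z_j\equiv z_{j-1}+z_{j-1}^{-2}\pmod\varpi$.
\item[(d)] In an active step, type $\II$ with $|z_{j-1}|^2\leq|\varpi|$ leads to type $\II$ with $\varpi z_j\equiv z_{j-1}^2\pmod{\varpi^2}$.
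\item[(e)] All other cases lead to type $\III$.
\end{enumerate}
In {\rm(b)}, {\rm(c)} and {\rm(d)} the sign is unchanged.
\end{proposition}

\begin{proof}
For $j=0$ take the frame $\left(\begin{smallmatrix}1&m\\0&1\end{smallmatrix}\right)$ with $m=\hat F^{(0)}$, which lies in $\cE_-$ by Lemma \ref{l:descent}. The differential equation gives $m_{i+2}\equiv(1-i)m_{i-1}$ for $i\geq1$, with error at most $|\varpi|\|m\|$. Hence $\|m\|=\max(|m_1|,|m_2|)$ and $|m_3|\leq|\varpi|\|m\|$, so $m$ has a type.

Suppose that the frame at stage $j-1$ has index $N$, and put $m=m^{\epsilon_{j-1}}$. Substituting $x^2/\varpi$ for $x$ gives an integral frame of index $2N$ for $F^{(j-1)}(x^2)$, to which Lemma \ref{l:unit} applies with $\eta\leq|\varpi|^2$. We obtain an integral frame of index $2N$ for $\hat F^{(j)}$, whose ratios have norms with product at most $|\varpi|^2$. Up to a scalar, its ratio of sign $\epsilon_{j-1}$ is congruent to
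\begin{equation}\label{eq:double}
c\varpi m_2x^{-1}+m_1x^{-2}+\varpi m_2x^{-4}
\end{equation}
modulo $\varpi^2m_1$, $\varpi^3m_2$ or $\varpi^2m_2$, according as $m$ has type $\I$, $\II$ or $\III$. So this doubling exchanges types $\I$ and $\II$, preserves the coordinate modulo $\varpi$, and preserves type $\III$. In an inactive step $2N$ is the required index, and we are done.

In an active step we must move the index in the direction $\epsilon_{j-1}$: by one if we keep the sign, and by two if we change it. Exchanging both the rows and the columns exchanges the two directions, so we may take $\epsilon_{j-1}=+$. From now on $m$ and $m^-$ denote the ratios of the doubled frame, scaled so that $\|m\|=1$ and $\|m^-\|\leq|\varpi|^2$. This frame is $\left(\begin{smallmatrix}1&m\\m^-&1\end{smallmatrix}\right)\operatorname{diag}(P,\tilde R)$.

Suppose first that $m$ has type $\I$, and scale it so that $m_1=1$. By \eqref{eq:double},
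$$m\equiv x^{-1}+bx^{-2}+\nu x^{-4}\pmod{\varpi^2},$$
where $b=m_2\equiv z_{j-1}$ and $\nu\equiv1\pmod\varpi$. Multiplying the frame on the left by $\left(\begin{smallmatrix}x-b&-1\\1&0\end{smallmatrix}\right)$ gives an integral frame of the next index. Its ratios are $(x-b-m^-)^{-1}$, of sign $-$, and
\begin{equation}\label{eq:one}
x-b-1/m\equiv-b^2x^{-1}+(\nu+b^3)x^{-2}-b^4x^{-3}+\cdots\pmod{\varpi^2}.
\end{equation}
This proves (c) and (d), and gives type $\III$ if $|\varpi|<|b|^2<1$.

Suppose now that $m$ has type $\II$ or $\III$. Scale it so that $m_2=1$ and put $\mu=m_1$, so $|\mu|<1$. There is $Q=x^2+q_1x+q_0\in\cO[x]$ with $\deg[Qm]_-\leq-3$, since the equations
$$\mu q_0+q_1+m_3=0,\qquad q_0+m_3q_1+m_4=0$$
have unit determinant. Also $(1-\mu x)m=-\mu^2+(1-\mu m_3)x^{-2}+\cdots$. Multiplying the frame on the left by $\left(\begin{smallmatrix}Q&-[Qm]_+\\1-\mu x&\mu^2\end{smallmatrix}\right)$ therefore gives an integral frame with index larger by two. Its ratio of sign $-$ is
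$$\frac{1-\mu x+\mu^2m^-}{Q-[Qm]_+m^-}=-\mu x^{-1}+(1+\mu q_1)x^{-2}+\cdots.$$
This has type $\III$ if $m$ does. If $m$ has type $\II$, then $m\equiv x^{-2}\pmod\varpi$ by \eqref{eq:double}. Then $Q\equiv x^2$, so the new ratio is also congruent to $x^{-2}$. It has type $\II$ and the same coordinate modulo $\varpi$, which proves (a).
\end{proof}

\begin{definition}
A \emph{state} consists of a type $\I$ or $\II$, a sign, and a point of $\overline{\F}_2$. An \emph{itinerary} $\sigma$ is a sequence of states indexed by $0\leq j\leq J$, starting with sign $+$ and obeying the reductions of rules (a)--(d). Thus a step of kind (d) goes from the point $0$ to an arbitrary point. We call such a step \emph{ramified}, call its endpoint a \emph{landing point}, and write $r(\sigma)$ for the number of ramified steps.
\end{definition}

If type $\III$ never occurs, the reductions of the $z_j$ define the itinerary of $F$. The map $z\mapsto z+z^{-2}$ in (c) is the Latt\`es map of $\sqrt{-3}$ on the supersingular curve $y^2+y=z^3$. We only need that every point of $\overline{\F}_2$ has three distinct preimages under it, all nonzero. In particular, finitely many itineraries end at a given state.

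\begin{proposition}\label{p:roots}
Let $a$ be stable and $u\in\cO$. For nonzero $F\in\Sigma(a)$ put $F^u=[(1+us)F]_-$.
\begin{enumerate}
\item If $\tau_{n+1}(F^u)=0$, then $F$ has an itinerary ending with type $\II$ and sign $+$, and $z_J\equiv u\pmod\varpi$. Moreover $\tau_n(F^u)\neq0$, and the kernel is spanned by a monic polynomial congruent to $s^n$ modulo $\varpi$.
\item Up to scalars, at most $2^{r(\sigma)}$ such $F$ have a given itinerary $\sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Substitute $x=s/\varpi$ in the last frame, and apply Lemma \ref{l:unit} with $\eta\leq|\varpi|^2$. We get a frame for $F^u$ of the same index $N$, whose first entry, made monic, is congruent to $s^N$ modulo $\varpi$. If $\epsilon_J=-$ then $N=n+1$ and $\tau_{n+1}(F^u)\neq0$. If $\epsilon_J=+$ and $m=m^+$, then up to a scalar the first coefficient of the new ratio is within $|\varpi|^2\|m\|$ of $m_1+\varpi um_2$. If it vanishes, then $m$ has type $\II$ and $z_J\equiv u$. Since type $\III$ only leads to type $\III$, this proves (1).

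For (2) we use Rouch\'e's theorem in the following form. If $g$ is a finite map of degree $d$ from a smooth rigid curve to an open disc of radius $1$, then so is any analytic function within $|\varpi|$ of $g$. Let $U_j\subset\mathbb{P}(\Sigma(a))$ be the set of $F$ following $\sigma$ up to stage $j$. We claim that the rational function $z_j$ is a finite map from $U_j$ to the residue disc prescribed by $\sigma$, of degree $2^{r_j}$, where $r_j$ counts the ramified steps so far.

For $j=0$ this holds because $z_0$ is a coordinate on the projective line. In steps (a), (b), (c) we have $U_j=U_{j-1}$, and $z_j$ is within $|\varpi|$ of the composite of $z_{j-1}$ with an isomorphism of residue discs. In step (d), the quotient of the first two coefficients in \eqref{eq:one} is within $|\varpi|$ of $-z_{j-1}^2/(1+z_{j-1}^3)$ on all of $U_{j-1}$. It is therefore a finite map to the open unit disc with twice the degree, and $U_j$ is the preimage of a subdisc, on which this quotient is $\varpi z_j$. This proves the claim. Finally, on $U_J$ the equation $\tau_{n+1}(F^u)=0$ is the vanishing of an analytic function within $|\varpi|$ of $z_J+u$.
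\end{proof}

\section{Eigenvalues of Hecke operators}\label{s:hecke}

From now on $k=2l+2$ and $n=\lfloor k/4\rfloor-1$, and we fix an embedding $\overline{\Q}\hookrightarrow\C_2$. The spaces of cusp forms of weight $k$ and levels $8$, $4$, $2$ have dimensions $k-3$, $k/2-2$, $\lfloor k/4\rfloor-1$, so there are $n+1$ newforms of level $8$.

Let $\mathcal{H}$ be the Hurwitz order in the Hamilton quaternions, and $\mathfrak p$ the maximal ideal of $\mathcal{H}\otimes\Z_2$. Let $V_l$ be the space of homogeneous polynomials of degree $l$ in $y_1,y_2,y_3$, modulo $y_1^2+y_2^2+y_3^2$. By the Jacquet-Langlands correspondence (\cite{jl}, \cite[\S56]{bh}), a newform $f\in S_k^{\mathrm{new}}(8)$ transfers to a quaternionic automorphic representation with the same components at odd primes. Its component at infinity is $V_l$, and its component at $2$ is trivial on $1+\mathfrak p^2$ but not on $1+\mathfrak p$.

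The order $\mathcal{H}$ has class number one and $\mathcal{H}^\times/\{\pm1\}\cong(\mathcal{H}/2)^\times$, so the space of automorphic forms of level $1+\mathfrak p^2$ is $V_l$ itself. On it, $5^{-l}T_5$ acts as the sum $T$ of the six rotations defined by $1\pm2\mathbf i$, $1\pm2\mathbf j$, $1\pm2\mathbf k$. The group $(1+\mathfrak p)/(1+\mathfrak p^2)$ acts as the group of diagonal rotations. Its three nontrivial characters are permuted transitively by $\mathcal{H}^\times$, so all of them occur in the eigenspace of $f$. Therefore $5^{-l}a_5(f)$ is an eigenvalue of $T$ on the space of polynomials
$$y_1^{b_1}y_2^{b_2}y_3^{b_3}\,\Phi(Y_1,Y_2,Y_3),\qquad Y_i=y_i^2,\quad\deg\Phi=n,$$
where $(b_1,b_2,b_3)$ is $(0,0,1)$ for odd $l$ and $(1,1,0)$ for even $l$. Distinct newforms give linearly independent eigenvectors. As $Y_1+Y_2+Y_3=0$, we can write $\Phi=Y_1^nP(s)$ with $s=Y_3/Y_1$ and $\deg P\leq n$. Let $P_f$ be the eigenvector of $f$.

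We expand $T$ as a differential operator. Let $L_1=y_2\partial_{y_3}-y_3\partial_{y_2}$, and define $L_2,L_3$ cyclically, so that $\sum L_i^2=-l(l+1)$. The operator $L_1^2$ acts on $\Phi$ as
\begin{equation}\label{eq:L}
4Y_2Y_3\delta^2+2\big((2b_2+1)Y_3-(2b_3+1)Y_2\big)\delta-(b_2+b_3+2b_2b_3),\qquad\delta=\partial_{Y_2}-\partial_{Y_3},
\end{equation}
and cyclically for the others. Put $\cA=\Z_2\langle\lambda\rangle$ and $D=2\,d/ds$, and let $\cD$ be the ring of operators $\sum_{i\geq0}c_i(s)D^i$ with $c_i\in\cA\ps s$. It is $2$-adically complete, and $\cD/2=\F_2[\lambda]\ps{s,D}$ is commutative. By \eqref{eq:L}, the operators $A_1=L_1^2+1$, $A_2=L_2^2+1$, $A_3=L_3^2$ lie in $\cD$, and
\begin{equation}\label{eq:A}
A_1\equiv D+s(1+s)D^2,\qquad A_3\equiv s^2D+s^2(1+s)D^2\pmod2.
\end{equation}
It follows that $[A_1,A_3]\equiv2(\partial_DA_1\,\partial_sA_3-\partial_DA_3\,\partial_sA_1)\equiv0\pmod4$. Since $A_1+A_2+A_3$ is an even integer, we get
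$$\textstyle\sum_iL_i^4\equiv\text{const}+2(A_3+A_1^2+A_1A_3+A_3^2)\pmod4.$$

Over $\Q_2$ the six rotations are $\exp(\pm\vartheta L_i)$, where $\vartheta=\arctan(-4/3)\in4\Z_2^\times$. Hence $T=\sum_{j\geq0}\frac{2\vartheta^{2j}}{(2j)!}\sum_iL_i^{2j}$. The terms with $j\leq1$ are constant. The coefficient has valuation $6$ for $j=2$ and at least $9$ for $j\geq3$, and it tends to zero. We conclude that
\begin{equation}\label{eq:H}
T=\text{const}+\frac{\vartheta^4}6H,\qquad H\in\cD,\qquad H\equiv A_3+A_1^2+A_1A_3+A_3^2\pmod2,
\end{equation}
with constant in $\Q_2$. The operator $H/2$ preserves the polynomials of degree $\leq n$ over $\Z_2$. So $HP_f=2\lambda_fP_f$ with $\lambda_f\in\cO$, and $\Q_2(\lambda_f)=\Q_2(a_5(f))$.

We use Weierstrass division in $\cD$. If $H$ is a unit times a distinguished polynomial of degree $d$ in $D$ modulo $2$, then $2$-adic approximation shows that every operator is congruent, modulo the left ideal generated by $H-2\lambda$, to a unique operator of order less than $d$.

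\begin{lemma}\label{l:zeros}
The polynomial $P_f$ has degree $n$, and its zeros lie in $|s|<1$. The numbers $\lambda_f$ are distinct.
\end{lemma}

\begin{proof}
Write $\Phi=Y_3^nQ(t)$ with $t=1/s$, and work with operators $\sum c_i(t)D^i$, where $c_i\in\cO\langle t\rangle$ and $D=2\,d/dt$. Formula \eqref{eq:A} holds in this chart with $A_1$ and $A_3$ exchanged, and \eqref{eq:H} follows as before. Now $H$ is a unit times $D$ modulo $2$. By division, any eigenvector satisfies $2Q'=cQ$ for some $c\in\cO\langle t\rangle$, and so has no zero in $|t|\leq1$. This gives the first assertion. Since no eigenvector vanishes at $t=0$, the eigenspaces have dimension one.
\end{proof}

We normalize $P_f$ to be monic. Its coefficients then lie in $\Q_2(\lambda_f)$.

\begin{lemma}\label{l:ode}
There are $a\in\cA\ps s$ and $b\in2\cA\ps s$ such that $4P_f''+2aP_f'+bP_f=0$ at $\lambda=\lambda_f$ for every $f$. We have $a\equiv s^2\pmod{(2,s^5)}$ and
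\begin{equation}\label{eq:a}
a_0\equiv2(n+1),\qquad a_1\equiv a_3\equiv2n\pmod4.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:A} and \eqref{eq:H} we have $H\equiv s^2D+(1+s^3+s^4)D^2\pmod{(2,s^2D^3)}$. So modulo $2$, $H$ is a unit times $D(D+\bar a)$ with $\bar a\equiv s^2\pmod{s^5}$. By division, the left ideal generated by $H-2\lambda$ contains a unique operator $D^2+aD+b$, and this reduces to $D(D+\bar a)$.

For \eqref{eq:a} we use the symmetry $Y_1\leftrightarrow Y_2$. Up to sign it acts by $P\mapsto(1+s)^nP(s^*)$, where $s^*=-s/(1+s)$. Conjugation by this involution fixes $H$ and sends $D$ to $-(1+s)^2D+2n(1+s)$. By uniqueness, it sends $D^2+aD+b$ to $(1+s)^4(D^2+aD+b)$. Comparing coefficients of $D$ gives
$$a(s)+\frac{a(s^*)}{(1+s)^2}=\frac{4(1-n)}{1+s}.$$
The coefficients of $1$, $s^2$ and $s^4$ yield
$$a_0=2(1-n),\qquad a_0+3a_1+2a_2=0,\qquad3a_0+10a_1+10a_2+5a_3+2a_4=0.$$
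Since $a_2\equiv1$ and $a_4\equiv0\pmod2$, this gives \eqref{eq:a}.
\end{proof}

\begin{lemma}\label{l:kernel}
There is $\tilde a\in\cA\ps s$, congruent to $a$ modulo $2$ and satisfying \eqref{eq:a}, with the following property. For every $f$, the polynomial $P_f$ lies in the kernel of the Hankel matrix of size $n+1$ of some nonzero element of $\Sigma(\tilde a|_{\lambda=\lambda_f})$ defined over $\Q_2(\lambda_f)$.
\end{lemma}

\begin{proof}
In the $2$-adic completion of $\cA(\!(s)\!)$, the series $a$ is a unit. By contraction, this ring contains unique elements $\psi\equiv0\pmod2$ and $U$ with
$$2\psi'+\psi^2+a\psi+b=0,\qquad2U'-(a+2\psi)U=1.$$
As $U\equiv1/a\pmod2$, successive approximation factors it as $U=s^{-2}U_+U_-$, where $U_+\in\cA\ps s^\times$, and $U_--1$ is divisible by $2$ and has only negative exponents. Put $\tilde a=a-2U_+'/U_+$. Since $U_+\equiv1\pmod{(2,s^3)}$, the coefficients of $1,s,s^3$ in $U_+'/U_+$ are even, so $\tilde a$ satisfies \eqref{eq:a}.

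Now specialize to $\lambda=\lambda_f$ and write $P=P_f$. By Lemma \ref{l:zeros}, $1/P\in\cE(s)$ has norm $1$. The series $2P'/P$ solves the equation for $\psi$, so it equals $\psi$. Therefore
$$(D-a)(U/P^2)=1/P^2.$$
By the differential equation, the zeros $s_i$ of $P$ are simple and satisfy $2P''(s_i)+a(s_i)P'(s_i)=0$. If
$$G=-\sum_i\frac1{2P'(s_i)^2(s-s_i)},$$
this relation says that $(D-a)G$ and $1/P^2$ have the same polar part at each $s_i$. Their difference thus lies in $\cE_+$. It follows that $F=[(U/P^2-G)/U_+]_-$ belongs to $\Sigma(\tilde a)$. As $PG$ is a polynomial, $[PF]_-=s^{-2}U_-/P$, which has degree exactly $-n-2$.
\end{proof}

The series $\tilde a$ is not stable, but becomes so after a change that is independent of $\lambda$. Fix $\xi\in\cO$ with
$$\xi^4+2\xi+2=0,$$
and put
$$u=n+\xi,\qquad a^*(s)=\tilde a(s+\xi^2)-\frac{2u}{1+us}.$$
Then $a_2^*\equiv1\pmod2$, and \eqref{eq:a} gives
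\begin{align*}
a_0^*&\equiv2(n+1)+\xi^4-2u\equiv0\pmod{2\xi^2},\\
a_1^*&\equiv2n+2\xi^2+2u^2\equiv0\pmod4,\\
a_3^*&\equiv2n+2u^4\equiv0\pmod4.
\end{align*}
Thus $a^*$ is stable for every $\lambda\in\cO$. The map $F\mapsto F^u(s-\xi^2)$ is a bijection $\Sigma(a^*)\to\Sigma(\tilde a)$, and translating a series translates the kernels of its Hankel matrices. Lemma \ref{l:kernel} therefore attaches to $f$ a nonzero $F_f\in\Sigma(a^*|_{\lambda=\lambda_f})$ with $\tau_{n+1}(F_f^u)=0$. By Proposition \ref{p:roots}, $F_f$ has an itinerary, which we call the \emph{itinerary of $f$}. Its coordinates satisfy
\begin{equation}\label{eq:end}
z_j\in\Q_2(\lambda_f,\varpi,\xi),\qquad z_J\equiv n+\xi\pmod\varpi.
\end{equation}
We call an itinerary \emph{admissible} if it ends at the state $(\II,+,n\bmod2)$.

To count itineraries, give each ramified step a weight $\rho>0$. Let $N_j^\pm$ be the total weight of the partial itineraries of length $j$ ending at $(\II,\pm,c)$, and $N_j^\I$ that of those ending with type $\I$, either sign, and point $c$. These numbers are independent of $c$. The triple $(N^+,N^-,N^\I)$ starts at $(1,0,1)$, and rules (a)--(d) send it to
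\begin{equation}\label{eq:rec}
(\rho N^+,\,N^\I,\,3N^++N^-)\ \text{ if }d_j=1,\qquad(N^\I,\,\rho N^-,\,N^++3N^-)\ \text{ if }d_j=0.
\end{equation}
For $\rho=2$ the solution is $(n_j+1,\,n_j,\,2n_j+1)$. In particular, the sum of $2^{r(\sigma)}$ over the admissible itineraries is $n+1$.

\begin{theorem}\label{t:partition}
Each admissible itinerary $\sigma$ is the itinerary of exactly $2^{r(\sigma)}$ newforms in $S_k^{\mathrm{new}}(8)$.
\end{theorem}

\begin{proof}
There are $n+1$ newforms, so it suffices to prove the upper bound. Over the closed disc $\Lambda=\{|\lambda|\leq1\}$, the spaces $\Sigma(a^*)$ form a trivial bundle of rank two. The equation $\tau_{n+1}(F^u)=0$ cuts out a curve in $\Lambda\times\mathbb{P}^1$, which is finite over $\Lambda$ because its fibers are finite by Proposition \ref{p:roots}. Let $C$ be the normalization of the underlying reduced curve. It is an affinoid, finite and flat over $\Lambda$.

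The itinerary is constant on each connected component of $C$. Indeed, suppose this is known up to stage $j-1$. Then $\epsilon_j$ is constant, and the first two coefficients of $m^{\epsilon_j}$ define an analytic map from the component to $\mathbb{P}^1$. The finitely many possible states at stage $j$ correspond to disjoint open discs in $\mathbb{P}^1$, which cover the image and miss the annulus of type $\III$. The image is a connected affinoid or a point, so it lies in just one of these discs.

Let $C_\sigma$ be the union of the components with itinerary $\sigma$. Applying Proposition \ref{p:roots} to a general fiber, we see that its degree $d$ over $\Lambda$ is at most $2^{r(\sigma)}$. At a point of $C_\sigma$, let $P$ be the monic generator of the Hankel kernel of $F^u(s-\xi^2)$, and let $\varphi$ be the coefficient of $s^n$ in $HP/2$. Since $\tau_n$ has no zeros on $C$, the function $\varphi$ is analytic. Since $P\equiv s^n\pmod\varpi$, it is congruent modulo $\varpi$ to a constant $\varphi_0\in\Z_2$. The norm of $\lambda-\varphi$ from $C_\sigma$ to $\Lambda$ is therefore congruent to $(\lambda-\varphi_0)^d$ modulo $\varpi$, and has at most $d$ zeros. If $f$ has itinerary $\sigma$, then $P=P_f$ above $(\lambda_f,F_f)$, so $\lambda_f$ is one of these zeros. The $\lambda_f$ are distinct by Lemma \ref{l:zeros}.
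\end{proof}

\section{Ramification of Hecke eigenvalues}\label{s:ram}

Read backwards, each ramified step extracts an approximate square root, and one expects it to double the ramification index. There is one periodic exception. Let $r_0(\sigma)\leq r(\sigma)$ be the largest $i$ such that the last $i$ landing points of $\sigma$, read backwards, are $1,0,1,0,\dots$. Let $e_f$ be the ramification index of $\Q_2(a_5(f))$ over $\Q_2$, so that $e_f\leq[K_f:\Q]$.

\begin{theorem}\label{t:ram}
If $f$ has itinerary $\sigma$, then $3e_f\geq2^{r(\sigma)-r_0(\sigma)}$.
\end{theorem}

\begin{proof}
Let $K=\Q_2(\lambda_f,\varpi,\xi)$ and $\gamma=\varpi/\xi$, so that $\varpi=-\gamma^4(1+\xi)$. Unless stated otherwise we compute in the ring $\cO_K/\varpi$, which has characteristic $2$. There $\xi=\gamma^3\neq0$ and $\xi^2=0$. Let $q=2^h$ be the largest power of $2$ such that $\xi$ is a $q$-th power in this ring. Then $q$ divides the normalized valuation of $\xi$ in $K$, which is $e(K/\Q_2)/4\leq3e_f$. It suffices to show that $r_0(\sigma)\geq r(\sigma)-h$.

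The element $\gamma^3$ is trivial in $K^\times/(K^\times)^q(1+\gamma\cO_K)$, a group killed by $q$. Hence $\gamma\in y^q(1+\gamma\cO_K)$ for some $y\in\cO_K$. Squaring twice, we find
\begin{equation}\label{eq:gamma}
\gamma^2\equiv y^{2q}\pmod\varpi,\qquad\gamma^4\in y^{4q}(1+\varpi\cO_K).
\end{equation}
Suppose that the coordinate before a ramified step is a $q'$-th power, with $q'\mid q$. By rule (d) and \eqref{eq:gamma}, the coordinate after it is $B(1+\xi)$, where $B$ is a $2q'$-th power. In particular it is a $\min(2q',q)$-th power. The other steps preserve the property of being a $q'$-th power. So for every ramified step after the first $h$, the element $B$ is a $2q$-th power.

Consider one of these later steps. Let $z$ and $z'=B(1+\xi)$ be the coordinates just before and after it. Let $z''$ be the coordinate just before the next ramified step, or $z_J$ if there is none. Each step of kind (c) in between adds a $2q$-th power, so
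$$z''=A+B\xi,\qquad A,B\text{ both $2q$-th powers.}$$
Recall that $\xi$ is not a $2q$-th power. We examine two cases.

\emph{If $z''\in\{\xi,1+\xi\}$, then the landing point is $1$ and $z=\gamma^2$.} Indeed, $(B+1)\xi$ is a $2q$-th power, so $B+1$ is not a unit, and $z'$ reduces to $1$. The map in rule (c) sends the point $1$ to $0$, where it cannot be applied again. It is injective on the residue class of $1$ in $\cO_K/\varpi$, and sends $1+\xi$ to $\xi$. Whether or not it is applied, we get $z'=1+\xi$. Then $z^2\equiv\varpi(1+\xi)\equiv\gamma^4\pmod{\varpi^2}$, so $z=\gamma^2$.

\emph{If $z''=\gamma^2$, then the landing point is $0$ and $z=\xi$.} Indeed, $B\xi$ is a $2q$-th power by \eqref{eq:gamma}, so $B$ is not a unit and $z'$ reduces to $0$. No step of kind (c) can intervene, so $z'=\gamma^2$. Then $z^2\equiv\varpi\gamma^2\equiv\gamma^6\pmod{\varpi^2}$, so $z=\gamma^3=\xi$.

By \eqref{eq:end} we have $z_J\in\{\xi,1+\xi\}$. Going backwards, the two cases alternate through the last $r(\sigma)-h$ ramified steps, as required.
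\end{proof}

\section{The Maeda-Tsaknias Conjecture}\label{s:maeda}

Theorems \ref{t:partition} and \ref{t:ram} reduce Theorem \ref{MainTh} to a count of itineraries. For $0<\rho\leq2$ let $\kappa=\kappa(\rho)\in(\sqrt3,2]$ be the positive root of
$$\kappa^3=3\kappa+\rho.$$

\begin{proposition}\label{p:count}
For $E\geq1$, the number of newforms in $S_k^{\mathrm{new}}(8)$ with $e_f\leq E$ is $O_\rho\big(E^{\log_2(2/\rho)}k^{\log_2\kappa}\big)$.
\end{proposition}

\begin{proof}
We have $\rho=\kappa(\kappa^2-3)\leq\kappa$. Induction on \eqref{eq:rec} therefore gives
$$\max(N_j^+,N_j^-)\leq\kappa^j,\qquad\min(N_j^+,N_j^-)\leq\rho\kappa^{j-1},\qquad N_j^\I\leq\kappa^{j+1}.$$

Put $M=\lfloor\log_23E\rfloor+1$. If $e_f\leq E$, the itinerary $\sigma$ of $f$ has $r(\sigma)-r_0(\sigma)<M$ by Theorem \ref{t:ram}. Cut $\sigma$ just after its $M$-th ramified step, or at its end if there are fewer than $M$, and say that the cut is at stage $j$. The state there has type $\II$ and point $0$ or $1$, so there are four possibilities. From there on the landing points alternate, so this state determines the rest of $\sigma$. After a landing at $1$, at least two steps precede the next ramified one. Hence at most $(J-j)/2+1$ ramified steps follow the cut.

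For $i\leq M$ we have $2^i\leq(2/\rho)^M\rho^i$. By Theorem \ref{t:partition}, the number of newforms in question is therefore at most
$$\sum_{j=0}^J4\,(2/\rho)^M\kappa^j\,2^{(J-j)/2+1}\ll(2/\rho)^M\kappa^J,$$
as $\kappa>\sqrt3$. Finally, $2^J\leq k$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{MainTh}}]
(1) The number of Galois orbits is $\sum_f[K_f:\Q]^{-1}\leq\sum_fe_f^{-1}$. Take $\rho=1$, for which $\kappa=2\cos(\pi/9)$ and $\log_2\kappa=0.9102\ldots$. By Proposition \ref{p:count}, each dyadic range of $e_f$ contributes $O(k^{\log_2\kappa})$. Thus
\begin{equation}\label{eq:sum}
\sum_fe_f^{-1}\ll k^{\log_2\kappa}\log k\ll k^{11/12}.
\end{equation}

(2) Take $E=k^\alpha$ with $0\leq\alpha<1/9$. The exponent of $k$ in Proposition \ref{p:count} is $\alpha\log_2(2/\rho)+\log_2\kappa(\rho)$. At $\rho=2$ it equals $1$, and since $\kappa'(2)=1/9$, its derivative there is $(1/9-\alpha)/(2\log2)>0$. It is therefore less than $1$ for $\rho$ slightly below $2$.

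(3) If $[K_f:\Q]\leq E$, then by \eqref{eq:end} every point in the itinerary of $f$ has degree at most $12E$ over $\F_2$. An itinerary is determined by its initial state and its landing points. With $M$ as above, the landing points after the $M$-th are determined by the $M$-th. So only $O_E(1)$ itineraries occur. Each has at most $M+J/2+1$ ramified steps, and so accounts for $O_E(k^{1/2})$ newforms.

(4) We build an admissible itinerary backwards. Suppose we have reached a state of type $\II$ and sign $\epsilon$ at a stage $j\geq4$. If $(\epsilon,d_j)$ is active, we make step $j$ ramified. Otherwise we make step $j$ of kind (a), which accepts either incoming sign, and we choose at stage $j-2$ the type $\II$ and the sign that is active for $d_{j-2}$. Step $j-1$ is then of kind (b) or (c), and in case (c) we choose a preimage outside $\F_2$. Step $j-2$ can now be made ramified. Once we reach a stage $1\leq j\leq3$ we complete the itinerary in any way, which is possible because $N_j^\pm>0$.

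The result has $r(\sigma)\geq J/3-O(1)$. None of the landing points that we chose equals $1$, except possibly the last, so $r_0(\sigma)=O(1)$. By Theorem \ref{t:partition} some newform has this itinerary, and Theorem \ref{t:ram} gives $e_f\gg2^{J/3}\gg k^{1/3}$.
\end{proof}

Corollary \ref{cor} follows as well. The eigenvalues $a_5(f)$ are distinct by Lemma \ref{l:zeros}, and $a_5(f)$ has degree $e_f$ over the maximal unramified extension $\Q_2^{\rm ur}$. The number of irreducible factors is therefore the left side of \eqref{eq:sum}.

\begin{remark}\label{r:sharp}
Eigenvalues that are conjugate over $\Q_2^{\rm ur}(\varpi,\xi)$ have the same itinerary. So the number of factors in Corollary \ref{cor} is at least one twelfth of the number of admissible itineraries. If the digits of $n$ alternate, then \eqref{eq:rec} with $\rho=1$ gives $N_{j+1}^\I=3N_{j-1}^\I+N_{j-2}^\I$. In these weights there are $\gg k^{0.9102}$ factors.
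\end{remark}

\section{Appendix: itineraries in small weights}

The table lists the sizes $2^{r(\sigma)}$ of the classes in Theorem \ref{t:partition}, computed from \eqref{eq:rec}.

\begin{center}
\begin{tabular}{l|l|l||l|l|l}
$k$&digits of $n$&class sizes&$k$&digits of $n$&class sizes\\ \hline
$8,10$&$1$&$2$&$24,26$&$101$&$2,2,2$\\
$12,14$&$10$&$1,1,1$&$28,30$&$110$&$2,2,2,1$\\
$16,18$&$11$&$4$&$32,34$&$111$&$8$\\
$20,22$&$100$&$2,1,1,1$&$36,38$&$1000$&$2,2,2,1,1,1$
\end{tabular}
\end{center}

For example, in weights $12$ and $14$ the three itineraries start at the three cube roots of unity. Since $\Q_2(\varpi,\xi)$ has residue field $\F_2$, at most one newform in each of these weights is rational. This agrees with \cite[Table 1]{roberts}.

\end{document}
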